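\documentclass[10pt,a4paper,envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\NE}{\mathrm{N}}
\newcommand{\OPT}{\mathrm{O}}
\newcommand{\PoS}{\mathrm{PoS}}
\newcommand{\POPoS}{\mathrm{POPoS}}
\newcommand{\POPoA}{\mathrm{POPoA}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\eps}{\varepsilon}

\title{The Price of Stability of Undirected Shapley Network Design Games
is $\Theta(\log\log k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We show that the price of stability of Shapley network design games on
undirected graphs with $k$ players is $\Theta(\log\log k)$. The best previous
bounds were $O((\log\log k)^2)$ from above and the constant $348/155$ from
below. In particular, the price of stability of these games is unbounded. The
upper bound holds for every Nash equilibrium that minimizes the potential
function, so the potential-optimal prices of stability and anarchy are
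$\Theta(\log\log k)$ as well. We also show that the known bound of
$O(\log\log k)$ on potential minima of multicast games is tight.
\end{abstract}

\section{Introduction}

When the users of a network also pay for it, a cheap design is of little value
unless they are willing to keep to it. The \emph{Shapley network design game}
of Anshelevich et al.~\cite{ADK} models this situation. Each of $k$ players
connects two terminals by a path in a graph with edge costs, and the users of
an edge split its cost evenly. The \emph{price of stability} compares the
cheapest Nash equilibrium with the cheapest network that connects all pairs.

These games have a potential function~\cite{Ros}, whose minima are equilibria.
This gives an upper bound of $H_k=\sum_{i=1}^k 1/i$, which is tight for
directed graphs~\cite{ADK}. For undirected graphs, Disser, Feldmann, Klimm and
Mihal\'ak~\cite{DFKM} lowered the bound to $(1-\Theta(1/k^4))H_k$, and
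Mamageishvili, Mihal\'ak and Montemezzani~\cite{MMM} lowered it to
$H_{k/2}+o(1)$. Recently, Mamageishvili~\cite{Mam} obtained the first
sublogarithmic bound, $O((\log\log k)^2)$. The best lower bound has remained
$348/155\approx2.245$, due to Bil\`o et al.~\cite{BCFM}. Whether the price of
stability is bounded by a constant has been the central open question about
the model (see, e.g.,~\cite{LL}).

More is known for special cases. In \emph{multicast} games all players share a
terminal. Here the bound $O(\log k/\log\log k)$ of Li~\cite{Li} was improved to
$O(\log\log k)$ in~\cite{Mam}, and a constant bound holds on quasi-bipartite
graphs~\cite{FHP}. In \emph{broadcast} games, every other vertex is moreover
the source of a player. For these, the work in~\cite{Fiat,LL} led to a constant
bound by Bil\`o, Flammini and Moscardelli~\cite{BFM}.

All the general upper bounds above are bounds on potential minima. Kawase and
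Makino~\cite{KM} showed that potential minima can cost
$\Omega(\sqrt{\log\log k})$ times the optimum, even in broadcast games. This
gives no lower bound on the price of stability, since other equilibria may be
much cheaper.

\subsection*{Our Contribution}

We determine the price of stability of undirected Shapley network design games
up to a constant factor: it is $\Theta(\log\log k)$.

In Section~\ref{sec:upper} we prove that every potential minimum costs
$O(\log\log k)$ times the optimum. As in~\cite{Mam}, we derive one inequality
for each threshold on the number of users of an edge, and apply it at
repeatedly squared thresholds. The rerouting in~\cite{Mam} multiplies the loads
of all heavily used edges by a logarithmic factor. Ours increases them only
additively, which saves a factor of $\log\log k$. It uses low-stretch spanning
trees~\cite{EEST} and the exchange of distances for capacities due to
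R\"acke~\cite{Rae} and to Andersen and Feige~\cite{AF}.

Our main result, in Section~\ref{sec:lower}, is a game in which \emph{every}
equilibrium costs $\Omega(\log\log k)$ times the optimum. It starts from a
hierarchy of groups of rapidly growing sizes, each of which would collectively
prefer a slightly shorter path, in the spirit of~\cite{KM}. A single player
never opens such a path. We therefore add auxiliary players who open it
whenever the group is not using it, and who withdraw once the group has moved.
They are expensive, but one set of them serves arbitrarily many copies of the
network. One of their teams is modeled on the directed $H_k$ example
of~\cite{ADK}.

Finally, Section~\ref{sec:multicast} shows that the bound of~\cite{Mam} on
potential minima of multicast games is tight. All our results are asymptotic,
and we do not optimize constants.

\section{Problem Definition and Preliminaries}

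A game consists of an undirected graph $G=(V,E)$ with real costs $c_e>0$, also
called \emph{lengths}, and terminal pairs $(s_i,t_i)$ for $i=1,\dots,k$. In a
\emph{strategy profile} $P$, player $i$ uses a simple $s_i$-$t_i$ path $P_i$.
The \emph{load} $k_e$ is the number of players using $e$, and player $i$ pays
$\sum_{e\in P_i}c_e/k_e$. The \emph{social cost} $\cost(P)$ is the total cost
of the used edges, and $\OPT$ denotes a profile minimizing it. A profile is a
\emph{Nash equilibrium} if no player can pay less by changing her path.

Every minimum of the potential $\Phi(P)=\sum_e c_eH_{k_e}$, where $H_0=0$, is a
Nash equilibrium. Such a \emph{potential minimum} $\NE$ satisfies
$\cost(\NE)\le\Phi(\NE)\le\Phi(\OPT)\le H_k\cost(\OPT)$. We write $\PoS(k)$,
$\POPoS(k)$ and $\POPoA(k)$ for the supremum, over all games with $k$ players,
of the ratio $\cost(\NE)/\cost(\OPT)$, where $\NE$ is a cheapest equilibrium, a
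cheapest potential minimum and a most expensive potential minimum,
respectively. Thus
\[ \PoS(k)\le\POPoS(k)\le\POPoA(k). \]

The \emph{price} of $e$ for player $i$ is $c_e/k_e$ if $e\in P_i$, and
$c_e/(k_e+1)$ otherwise. In an equilibrium, $P_i$ is a shortest path for these
prices. Hence no subpath of $P_i$ has a higher price than a walk with the same
ends. We will often use the following standard consequence.

\begin{lemma}\label{lem:common}
In a Nash equilibrium, two paths that both contain the vertices $u$ and $v$
coincide between $u$ and $v$.
\end{lemma}
\begin{proof}
Suppose that $P_i$ and $P_j$ have different $u$-$v$ subpaths $S$ and $S'$. As
$P_i$ is simple, $S'$ has an edge outside $P_i$. So the price of $S'$ for
player $i$ is less than $\sum_{e\in S'}c_e/k_e$, and therefore
$\sum_{e\in S}c_e/k_e<\sum_{e\in S'}c_e/k_e$. The reverse inequality follows by
symmetry, a contradiction. \qed
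\end{proof}

\section{A General Upper Bound}\label{sec:upper}

We use the following result of Elkin, Emek, Spielman and Teng~\cite{EEST}.
Every connected graph with $\nu$ vertices and positive edge lengths $\ell_f$
has a distribution over spanning trees $T$ such that, for every edge $f$, the
expected distance in $T$ between the ends of $f$ is
$O(\log^2\nu\log\log\nu)\,\ell_f$. This extends to multigraphs by keeping only
a shortest edge of each parallel class.

Throughout this section, $k_e$ is the load of $e$ in a fixed potential minimum
$\NE$, and costs are scaled so that $\cost(\OPT)=1$.

\begin{lemma}\label{lem:threshold}
There is an integer $Q\ge3$ with $Q=O(\log^5k)$ such that, for every integer
$K\ge1$,
\[
 \sum_{e:\,k_e\le K}c_eH_{k_e}\;\le\;2+\ln(KQ^2)+\ln Q\sum_{e:\,K<k_e\le KQ^2}c_e .
\]
\end{lemma}
\begin{proof}
Take disjoint copies of the networks used by $\NE$ and by $\OPT$, and identify
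corresponding terminals. Suppress all non-terminal vertices of degree two,
adding up the costs. Loads are constant along the suppressed paths. The
resulting multigraph $G'$ has $O(k^2)$ vertices. Indeed, $\OPT$ is a forest
with at most $2k$ leaves, and by Lemma~\ref{lem:common} every vertex of degree
at least three in $\NE$ is an end of the common subpath of two players.

A profile in $G'$ yields a profile in $G$ of no larger potential, since $H$ is
increasing and subadditive. So every profile in $G'$ has potential at least
$\Phi(\NE)$. Let $\alpha=O(\log^3k)$, $\alpha\ge1$, be the stretch bound above
for graphs of the size of $G'$, and put $Q=\lceil\alpha H_k(H_k+1)\rceil+1$.

Give each $\NE$-edge the capacity $u_e=\min\{k_e,KQ\}$ and each $\OPT$-edge the
capacity $u_e=KQ$. Let $\ell_e=c_e/u_e$. In every component of $G'$ draw a
spanning tree for the lengths $\ell$, and let $T$ be the union of these trees.
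For $e\in T$, let $x_e$ be the total capacity of the edges whose ends are
joined in $T$ through $e$. This is the capacity of the fundamental cut of $e$.
Put $x_e=0$ for $e\notin T$, and $y_e=x_e/u_e$. Then
$\sum_ec_ey_e=\sum_e\ell_ex_e=\sum_fu_f\,\mathrm{dist}_T(f)$, whose expectation
is at most $\alpha\sum_fc_f\le\alpha(H_k+1)$. Fix $T$ with
\begin{equation}\label{eq:y}
 \sum_ec_ey_e\le Q/H_k .
\end{equation}

In every path of $\NE$, replace each edge of load at most $KQ$ by the path in
$T$ between its ends. Then reduce the resulting walks to simple paths. The new
load $k'_e$ is at most $x_e$ on $\OPT$-edges and at most $k_e+x_e$ on
$\NE$-edges.

We claim that an $\NE$-edge $e$ with $k_e\le K$ is unused unless $y_e\ge Q$.
This is clear if $e\notin T$. If $e\in T$ and $y_e<Q$, then $x_e<KQ$. So the
fundamental cut of $e$ contains no $\OPT$-edge and no edge of load above $KQ$.
Hence it separates no terminal pair, and the new paths can cross it only via
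$e$. Each of them crosses it an even number of times, and thus avoids $e$.

Using $\ln(1+y)\le\ln Q+y/Q$ and $H_{a+x}-H_a\le\ln(1+x/a)$, we obtain
\[
H_{k'_e}\le\begin{cases}
 1+\ln(KQ^2)+y_e/Q &\text{for $\OPT$-edges,}\\
 H_k\,y_e/Q &\text{for $\NE$-edges with }k_e\le K,\\
 H_{k_e}+\ln Q+y_e/Q &\text{for $\NE$-edges with }K<k_e\le KQ^2,\\
 H_{k_e}+y_e/Q &\text{for $\NE$-edges with }k_e>KQ^2.
\end{cases}
\]
In the last case we used $x_e/k_e\le y_e/Q$. Multiply by $c_e$ and sum. By
\eqref{eq:y}, the terms containing $y_e$ contribute at most $1$. As the sum is
at least $\Phi(\NE)$, the lemma follows. \qed
\end{proof}

\begin{theorem}\label{thm:upper}
$\POPoA(k)=O(\log\log k)$.
\end{theorem}
\begin{proof}
For integers $t\ge1$ let $S_t=\frac1{\ln Q}\sum_{e:\,k_e\le Q^{2t}}c_eH_{k_e}$.
The edges with $Q^{2t}<k_e\le Q^{2t+2}$ have $H_{k_e}\ge2t\ln Q$, so they cost
at most $(S_{t+1}-S_t)/(2t)$. Lemma~\ref{lem:threshold} with $K=Q^{2t}$ gives
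\[ S_t\le 2t+4+\frac{S_{t+1}-S_t}{2t}. \]
We show $S_t\le12t$ by downward induction. If $Q^{2t}\ge k$, then $S_{t+1}=S_t$
and the claim holds. Otherwise
$(2t+1)S_t\le2t(2t+4)+12(t+1)\le12t(2t+1)$.

The used edges of load at most $Q^2$ therefore cost at most
$S_1\ln Q\le12\ln Q$. Those with $Q^{2t}<k_e\le Q^{4t}$ cost at most
$S_{2t}/(2t)\le12$. Taking $t=1,2,4,\dots$, the remaining loads are covered by
$O(\log\log k)$ such ranges. \qed
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

Let $d$ be a large integer. We construct a game with $2^{2^{O(d)}}$ players in
which every equilibrium costs at least $d/10$ times the optimum. It consists of
many copies of a \emph{base network}, each with its own players, called
\emph{residents}, and of further players, called \emph{agents}, who are shared
by all copies. We regard edges as line segments. Every point of an edge that
the construction refers to becomes a vertex by subdivision.

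\subsection{The Base Network}

Take a path with vertices $0,1,\dots,2^d$ and unit edges, and identify its two
ends to a vertex $r$. We call this cycle the \emph{ring}, and its other
vertices \emph{nodes}. Let $h_z$ be the largest power of two dividing the node
$z$. The nodes form a binary tree with $d$ layers and root $2^{d-1}$, in which
the children of $z$ are $z\pm h_z/2$. Each of $z\pm h_z$ is an ancestor of $z$
or equals $r$. The direction from $z$ towards its parent is \emph{inner} (for
the root, choose either direction), and the opposite direction is \emph{outer}.
This distinguishes the inner and the outer child of $z$.

The root and all inner children have \emph{type} $1$. The outer child of a node
of type $\tau$ has type $\tau+1$. Let $w(z)$ be the sum of the squared types of
$z$ and its ancestors, and call $z$ \emph{active} if $w(z)\le12d$. For a random
node of a given layer, the type is at least $\tau$ with probability at most
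$2^{1-\tau}$, so its square has expectation at most $6$. Hence $w$ has
expectation at most $6d$, and at least half of each layer is active. Thus
\begin{equation}\label{eq:mass}
 \sum_{z\text{ active}}h_z\ge d\,2^{d-2}.
\end{equation}

Fix an active node $z$ of type $\tau$. \emph{Whenever $z$ is fixed, we measure
lengths and prices in units of $h_z$}, and we omit the index $z$ where possible.
Put $\delta_\tau=1/(10\tau)$ and
\[
 \eps=\delta_\tau-\delta_{\tau+1},\quad \eta=\frac{\eps^2}{100},\quad
 B=2^{2^{C(13d-w(z))}},\quad m=B^{4/\eta},\quad K=mB^2 .
\]
Here $C$ is an absolute integer constant, chosen below, and $4/\eta$ is an
integer. Since $\tau\le d$ and $d$ is large, $B$ exceeds any fixed power of
$2^d/\eta$. We use this without further mention.

We add a path $\pi_z$ through vertices $v_0=z,v_1,v_2,v_3$, where $v_1$ and
$v_2$ are new. If $z$ is an outer child, then $v_3$ is the vertex $v_1$ of its
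parent. If $z$ is an inner child, then $v_3$ is the vertex $v_2$ of its parent.
For the root, $v_3=r$. We assign \emph{positions} along the line underlying the
ring. Measured from $z$ in the inner direction, $v_0,v_1,v_2,v_3$ have the
positions
\[ 0,\qquad-\delta_{\tau+1}/2,\qquad\delta_1/2,\qquad1-\delta_\tau . \]
The last value agrees with the position that $v_3$ has received from the
parent. (For the root it only serves to define a length.) The edge
$\sigma_t=v_{t-1}v_t$ has as its length $|\sigma_t|$ the distance between these
positions. Write $\lambda_0=0$ and $\lambda_t=|\sigma_1|+\dots+|\sigma_t|$. Then
\[
 |\sigma_t|\ge\eps/2,\qquad\lambda_2\le0.1,\qquad
 |\sigma_3|=1-\delta_\tau-\delta_1/2,\qquad\lambda_3=1-\eps\ge0.95 .
\]

Node $z$ has $K$ residents, all with terminals $z$ and $r$. Their
\emph{intended path} follows $\pi_z$ and then the rest of the intended path of
the parent. The ring costs $2^d$ and serves all residents. By \eqref{eq:mass},
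the intended paths cost at least $0.95\,d\,2^{d-2}$.

The \emph{region} $U$ of $z$ consists of the ring edges between $z-h_z$ and
$z+h_z$, and of the paths $\pi_u$ of all active proper descendants $u$ of $z$.
It meets the rest of the base network only in the \emph{contacts}
$v_0,v_1,v_2,z\pm h_z$. The \emph{territory} $U\cup\pi_z$ has total length at
most $d+3$, and it meets the rest only in its \emph{boundary}
$\{z\pm h_z,v_3\}$.

Let $\xi$ denote the absolute value of the position relative to $z$. It changes
at unit speed along every edge of $U$. We have $\xi(z\pm h_z)=1$ and
$\xi(v_i)\le\min\{\lambda_i,0.05\}$ for $i\le2$. An \emph{excursion} is a path
in $U$ between two distinct contacts with no contact in its interior.

\begin{lemma}\label{lem:excursion}
Every excursion has an end $v_i$ with $i\le2$. It attains every value of $\xi$
in $[\xi(v_i),0.45]$, and so has length at least $0.4$. If its other end is
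$z\pm h_z$, then it attains every value in $[\xi(v_i),1]$.
\end{lemma}
\begin{proof}
The only point of $U$ with position $0$ is $z$, so no excursion joins $z-h_z$
to $z+h_z$. If neither end is $z\pm h_z$, then one end is $v_1$ or $v_2$. The
excursion then contains the edge $\sigma_3$ of a child of $z$, which reaches
$\xi=1/2-\delta_1/4>0.45$. The rest follows by continuity. \qed
\end{proof}

\subsection{Agents}

In the next subsection we attach a tree to every active node of the base
network, and we describe a set of agents. An agent is given by an \emph{entry}
point, a set of \emph{exit} points, and a positive \emph{budget}. The game
contains $Z$ disjoint copies of the base network with its trees and residents.
Each agent has two new terminals of her own. The first is joined to her entry
in every copy, and the second to each of her exits in every copy, by
\emph{access edges} of cost $R$. Her two terminals are also joined by a
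\emph{home edge}, whose cost is $2R$ plus her budget.

In this paragraph and the next lemma, costs are not rescaled. Let $A$ be the
number of agents, $\beta$ an integer upper bound on the budgets, and $\rho$ the
number of residents of one copy. We choose
\[ R=A\beta+(2A+1)\rho\,2^d+1,\qquad Z=A(2R+\beta). \]

\begin{lemma}\label{lem:normal}
In every Nash equilibrium, residents stay in their copy. Every agent uses
either her home edge, or two of her own access edges and a path within one
copy. No home edge or access edge is shared.
\end{lemma}
\begin{proof}
Let $D$ be the sum of the degrees of the agents' terminals in the network of
used edges. The used home and access edges cost at least $DR$. The agents pay
at most $A(2R+\beta)$ in total. A resident pays at most $2^d$, and she can
contribute to these edges only if a used access edge touches her copy. There
are at most $D$ such copies. Hence $DR\le A(2R+\beta)+D\rho\,2^d$, and the
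choice of $R$ gives $D\le2A$. So each of the $2A$ terminals has degree exactly
one, and no path passes through it. \qed
\end{proof}

We may thus say that an agent is either \emph{at home} or \emph{in a copy}. In
the second case, her \emph{route} is her path from her entry to an exit. In an
equilibrium, the price of her route is at most her budget, and at most the
price of any other route in any copy. In particular, she leaves at the first of
her exits that she meets. An agent is at home only if no route has a price
below her budget.

\subsection{The Crew of a Node}

Each active node $z$ has a \emph{crew} of agents of four kinds. If the
residents of $z$ avoid $\pi_z$ in some copy, the \emph{igniter} can enter it.
She attracts the \emph{keys}, who make a long edge affordable in a single copy.
Across this edge come the \emph{detectors}, who travel almost for free along
the residents' path. They share the costs of the \emph{builders}, who make
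$\pi_z$ so cheap that the residents switch to it. Without the residents in $U$,
the crew cannot afford to stay.

The tree attached to $z$ consists of an edge from $z$ to a new vertex, the
\emph{tip}, an edge from $z$ to a new vertex, the \emph{hub}, and three paths
$W_1,W_2,W_3$ starting at the hub. The edge to the tip is the \emph{fuse} and
has length $\varphi=1/(20B)$. The edge to the hub is the \emph{trunk} and has
length $\Gamma$, defined below. Put $\theta=1+\eps/4$.

\paragraph{Detectors.}
For $t=1,2,3$, the \emph{levels} of team $t$ are the multiples of $1/m$ in the
interval
\[ J_t=\bigl((1+\eps/2)\lambda_{t-1},\,(1+\eps/2)\lambda_t\bigr)\subset(0,1) \]
that have distance at least $\eta$ from $0$, $\xi(v_1)$, $\xi(v_2)$ and $1$.
Their number $n_t$ satisfies $n_t\ge m((1+\eps/2)|\sigma_t|-9\eta)$, and
$n_1+n_2+n_3\le m$. The path $W_t$ has length $n_t(1-\eta)/m$. Detector
$j\in\{1,\dots,n_t\}$ of team $t$ has her entry on $W_t$ at distance
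$j(1-\eta)/m$ from the hub. Her exits are all points of $U$ at which $\xi$
equals the $j$-th level of the team. Every detector has the budget
\[ \bigl((1-\eta)\ln m+2\bigr)/m . \]
At most $m(\theta|\sigma_t|+2\eta)$ of the entries on $W_t$ lie within distance
$\theta|\sigma_t|$ of the hub. Since
$\eps|\sigma_t|/4-11\eta\ge\eps^2/8-11\eta\ge\eta$, we get:
\begin{equation}\label{eq:beyond}
 \text{at least $\eta m$ detector entries on $W_t$ lie beyond distance }\theta|\sigma_t|.
\end{equation}

\paragraph{Builders.}
There are again three teams, which we define in the order $t=3,2,1$. Team $t$
has $b_t$ members and a parameter $X_t$. With $Y_t=X_t+b_t$, we set
\[ X_3=K^4,\qquad X_2=Y_3^4,\qquad X_1=Y_2^4 . \]
Let $b_t$ be the least $b$ with
$\sum_{j=1}^b1/((j+X_t)\ln(j+X_t))\ge10|\sigma_t|/\eps$. Define
\[
 \Delta_j=\frac{\gamma}{(j+X_t)\ln(j+X_t)},\qquad p_j=\sum_{a=1}^j\Delta_a,\qquad
 F_j(b)=\sum_{a=1}^j\frac{\Delta_a}{b+j-a+1},
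\]
where $\gamma\in[\eps/20,\eps/10]$ is chosen so that $p_{b_t}=|\sigma_t|$. We
suppress the dependence on $t$. Builder $j$ of team $t$ has her entry on $W_t$
at distance $\theta p_j$ from the hub. Her only exit is on $\sigma_t$ at
distance $p_j$ from $v_{t-1}$. Her budget is
\[ f_j=F_j(K+2B)+\theta F_j(0). \]
Note that $F_j(b)$ is the price that builder $j$ pays on $\sigma_t$ if builders
$1,\dots,j$ walk from $v_{t-1}$ to their exits and $b$ other players use all of
$\sigma_t$. The corresponding price on $W_t$ is $\theta F_j(b)$.

\paragraph{Keys and igniter.}
Let $\Gamma=Y_1$ and $M=Y_1^6$. There are $M$ keys. All of them have the hub as
their entry and the tip as their exit, and key $j$ has the budget
\[ \frac{\Gamma+\varphi}{j}-\frac{\varphi}{2j(j+1)} . \]
There is one igniter. Her entry is the tip, her exits are all points of $U$
with $\xi=1/4$, and her budget is $2\varphi$.

\medskip
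The crew of $z$ and its residents in one copy number at most $2M$ players.
Comparing the sum that defines $b_t$ with an integral gives
$\ln Y_t\le e^{10/\eps+2}\ln X_t$. Hence
$\log_2\log_2M\le\log_2\log_2B+O(\tau^2)$, with an implied constant that does
not depend on $C$. We fix $C$ so large that
\begin{equation}\label{eq:sizes}
 M_z^2\le B_p\qquad\text{whenever $p$ is the parent of the active node $z$.}
\end{equation}

The next lemma collects the estimates needed for the builders.

\begin{lemma}\label{lem:F}
For builder $j$ of team $t$ and $x=j+X_t$, the following hold.
\begin{enumerate}
\item[(a)] $p_j/x\le F_j(X_t)\le F_j(0)\le(p_j+0.3\eps)/x$.
\item[(b)] $F_j(K+3B)+\theta F_j(0)\le f_j-Y_t^{-3}$.
\item[(c)] $F_j(0)+\theta F_j(\eta m)\le f_j-Y_t^{-3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Only the last inequality needs an argument. We have
\[
 xF_j(0)-p_j=\sum_{a=1}^j\frac{\Delta_a(X_t+a-1)}{j-a+1}
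 \le\gamma\sum_{a=1}^j\frac1{(j-a+1)\ln(a+X_t)} .
\]
In the last sum, the terms with $a\ge j/2$ add up to at most
$H_j/\ln(x/2)\le2$, and the others add up to at most $1$.

(b) The term $a=j$ alone gives $F_j(K+2B)-F_j(K+3B)\ge\Delta_j/K^2$. This is at
least $Y_t^{-3}$, because $\Delta_j\ge Y_t^{-2}$ and $K^2\le Y_t$.

(c) Write
\[
 D(b)=F_j(0)-F_j(b)=\sum_{u=1}^j\frac{\Delta_{j-u+1}\,b}{u(u+b)},\qquad
 g(b)=\sum_{u=1}^j\frac{b}{u(u+b)} .
\]
It suffices to show $\theta D(\eta m)-D(K+2B)\ge\Delta_j/K^2$. As the
$\Delta_a$ decrease, $D(\eta m)\ge\Delta_jg(\eta m)$. For $u\le x/2$ we have
$\Delta_{j-u+1}/\Delta_j\le(1-u/x)^{-2}\le1+6u/x$. Splitting the sum at $u=x/2$,
and using $K+2B\le2K$, $p_j\le1$ and $x\ge K^4$, we get
\[
 D(K+2B)-\Delta_jg(K+2B)\le\Delta_j\frac{12KH_j}{x}+\frac{8K}{x^2}\le\frac{\Delta_j}{K}.
\]
So it is enough to prove $\theta g(\eta m)-g(K+2B)\ge\eps/16$. We have
\[
 g(K+2B)-g(\eta m)=\sum_{u=1}^j\Bigl(\frac1{u+\eta m}-\frac1{u+K+2B}\Bigr)
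 \le\min\Bigl\{\frac j{\eta m},\ln\frac{2K}{\eta m}\Bigr\}.
\]
If $j\le\sqrt m$, this is at most $\eps/16$, while $(\eps/4)g(\eta m)\ge\eps/8$.
If $j>\sqrt m$, it is at most $3\ln B$, while
$(\eps/4)g(\eta m)\ge(\eps/16)\ln m=(25/\eps)\ln B$. \qed
\end{proof}

\subsection{The Equilibria}

Fix a Nash equilibrium. Order the active nodes by non-increasing $M_z$. By
\eqref{eq:sizes}, ancestors precede descendants. We prove the following
statement by induction along this order.
\begin{quote}
$(*)$ In every copy the residents of $z$ use their intended path, and the whole
crew of $z$ is at home.
\end{quote}
For Lemmas~\ref{lem:outside}--\ref{lem:nobad}, fix $z$ and assume $(*)$ for all
earlier nodes. Agents and residents mentioned without a node are those of $z$.
The tree attached to $z$ is a dead end for everyone but its crew.

\begin{lemma}\label{lem:outside}
In every copy, any player can walk between any two boundary vertices at a price
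of at most $2^{d+1}/M^2$. Fewer than $B$ players other than the residents and
the crew use the territory.
\end{lemma}
\begin{proof}
Every boundary vertex is $r$ or lies on the intended path of an ancestor. Such
a path has length at most $2^d$, and by $(*)$ and \eqref{eq:sizes} its edges
have load at least $M^2$. This proves the first statement.

Players of earlier nodes avoid the territory by $(*)$, so its loads are at most
$2^{d+1}M$. Consider a player of a later node that is not a descendant of $z$.
If she uses the territory, she crosses it between two boundary vertices. She
then traverses $\sigma_3$ or an excursion, at a price of at least
$0.4/(2^{d+1}M)$. This contradicts the first statement. Only the players of
descendants remain, and by \eqref{eq:sizes} there are at most
$2^{d+1}\sqrt B<B$ of them. \qed
\end{proof}

Together with the igniter, these other players thus add at most $B$ to any load
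in the territory. Keys never enter the territory.

By Lemma~\ref{lem:common}, all residents in a copy use the same path, which we
call the \emph{stream}. A copy is \emph{good} if its stream begins with $\pi_z$.
The stream is then the intended path, by Lemma~\ref{lem:common} applied to
$v_3$ and $r$. Otherwise the copy is \emph{bad}. In a bad copy, the stream
follows $\pi_z$ up to some $v_i$ with $i\le2$ and continues with an excursion.
This excursion ends either at some $v_{i'}$ with $i<i'\le2$, or at $z\pm h_z$,
in which case we put $i'=3$. By Lemma~\ref{lem:excursion},
\begin{equation}\label{eq:cross}
 \text{this excursion attains $\xi=1/4$ and all of $J_t$ for $i<t\le i'$.}
\end{equation}
The stream up to the end of this excursion lies in the territory. So any player
can follow it at a price of at most $(d+3)/K$.

\begin{lemma}\label{lem:straight}
Every builder in a copy walks from $z$ to her exit along $\pi_z$.
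\end{lemma}
\begin{proof}
We use induction on the team $t$. Let $j$ be the largest index of a builder of
team $t$ in the copy, and let $x=j+X_t$. Builders of earlier teams use neither
$\sigma_t$ nor $U$. So the loads on $\sigma_t\cup U$ are at most
$K+B+m+\sum_{t'>t}b_{t'}+j\le x$. On $W_t$, builder $j$ pays at least
$\theta F_j(m)\ge\theta p_j/x$. Let $L$ be the length of her route within
$\sigma_t\cup U$. Lemma~\ref{lem:F}(a) gives
\[ \frac{\theta p_j+L}{x}\le f_j\le\frac{(1+\theta)(p_j+0.3\eps)}{x}, \]
and hence $L<p_j+\eps$.

Suppose that she leaves $\pi_z$. Then her route contains an excursion. If
$t\le2$, then $L\ge0.4>p_j+\eps$. If $t=3$ and she reaches her exit from $v_2$
along $\sigma_3$, then $L\ge p_j+0.4$. Otherwise she reaches $v_3$ without using
$\sigma_3$. Her route then contains an excursion ending at $z\pm h_z$, so
$L\ge1-\delta_1/2=|\sigma_3|+\delta_\tau\ge p_j+\eps$. Each case is a
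contradiction.

Thus builder $j$ follows $\pi_z$ and passes the exits of all other builders of
her team in the copy. Lemma~\ref{lem:common} gives the claim for them. \qed
\end{proof}

The \emph{detour} of a detector is the total length of the edges of $U$ that
lie on her route but not on the stream.

\begin{lemma}\label{lem:detour}
Every detector in a copy has a detour of less than $\eta$. Consequently, a good
copy contains no detector, and in a bad copy every detector follows $\pi_z$
from $z$ to $v_i$.
\end{lemma}
\begin{proof}
Take a detector $D$ of largest detour in the copy, and suppose that her detour
is at least $\eta$. By Lemma~\ref{lem:common}, her route from $z$ first
coincides with the stream and is then disjoint from it. Let $S$ be the part of
her route after its last contact. It lies in $U$, and it has length at least
$\eta$ by the choice of the levels. Both $S$ and the part off the stream are
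final pieces of the route, so one contains the other. In either case, the final
piece of length $\eta$ lies in $S$ and off the stream.

Let $y$ be the point of her route at distance $x\le\eta/2$ from its end, and
let $D'$ be any detector passing through $y$. By Lemma~\ref{lem:common}, $D$
and $D'$ agree from $z$ to $y$. By the choice of $D$, detector $D'$ travels at
most $x$ in $U$ after $y$. She cannot meet another contact, since a further
length $\eta$ in $U$ would have to follow. So her level is within $x$ of
$\xi(y)$.

As $D'$ leaves at the first exit she meets, her level is not attained on $S$
before $y$. This part of $S$ starts at a contact. It therefore covers an
interval of values of $\xi$ that ends at $\xi(y)$ and has length at least
$\eta-x\ge x$. Hence the levels of all such $D'$ lie on the same side of
$\xi(y)$, in an interval of length $x$. There are at most $xm+1$ such levels.

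No resident passes through $y$, and by Lemma~\ref{lem:straight} no builder
does. So $D$ pays at least
\[
 \int_0^{\eta/2}\frac{dx}{B+1+xm}=\frac1m\ln\Bigl(1+\frac{\eta m}{2B+2}\Bigr)
 \ge\frac1m\ln\frac m{B^2}=\frac{(1-\eta)\ln m+2\ln B}{m}.
\]
This exceeds her budget, a contradiction.

Every detector travels at least $\eta$ in $U$. In a good copy, all of this
would be detour. The same is true in a bad copy for a detector who leaves the
stream before $v_i$. \qed
\end{proof}

We will use the following observation twice. If the trunk and the fuse of a
copy are used only by keys, and $j$ is the largest index among them, then key
$j$ pays at least $(\Gamma+\varphi)/j$, which exceeds her budget. Hence
\begin{equation}\label{eq:keys}
 \text{in a copy with a key, some non-key uses the trunk or the fuse.}
\end{equation}

\begin{lemma}\label{lem:good}
A good copy contains no member of the crew.
\end{lemma}
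\begin{proof}
It contains no detector by Lemma~\ref{lem:detour}. Suppose that it contains a
builder. Take the largest team $t$ that is present, and the largest index $j$
present in this team. By Lemma~\ref{lem:straight}, no other team of builders
uses $\sigma_t$. So builder $j$ pays at least $F_j(K+B)+\theta F_j(0)>f_j$, a
contradiction.

Next, the igniter would have to travel at least $1/4-0.05$ in $U$, where the
loads are now at most $B$. She would pay at least $0.2/B>2\varphi$. So she is
absent, and by \eqref{eq:keys} so are the keys. \qed
\end{proof}

\begin{lemma}\label{lem:nobad}
No copy is bad.
\end{lemma}
\begin{proof}
Suppose that there is a bad copy. By \eqref{eq:cross}, the igniter has a route
there of price at most $\varphi+(d+3)/K<2\varphi$. So she is not at home.

\emph{Keys.} Two keys cannot be in different copies, since each could move to
the other's copy and pay less than the other pays now. Some key is in a copy,
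since otherwise key $1$ could join the igniter at the price $\Gamma+\varphi/2$,
which is below her budget. Let $g$ be the copy containing keys. It is bad by
Lemma~\ref{lem:good}; from now on $i$ and $i'$ refer to $g$. If some key is at
home, let $j$ be the smallest such index. By \eqref{eq:keys} and
$\Gamma\ge\varphi$, her price in $g$ is at most
$(\Gamma+\varphi)/j-\varphi/(j(j+1))$, which is below her budget. So all keys
are in $g$, and there the trunk has price at most $\Gamma/M=Y_1^{-5}$.

There are at most $\Gamma$ detectors and builders, and their budgets are below
$1$. They cannot afford the trunk in a copy without keys. Hence each of them is
in $g$ or at home.

\emph{Detectors.} Let $i<t\le i'$, and suppose that $j$ is the smallest index
of a detector of team $t$ at home. By \eqref{eq:cross}, she can reach an exit
in $g$ along $W_t$, the trunk and the stream. Her price is at most
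\[ \frac{(1-\eta)H_j}{m}+Y_1^{-5}+\frac{d+3}K<\frac{(1-\eta)\ln m+2}{m}, \]
a contradiction. So all detectors of these teams are in $g$.

\emph{Builders.} We show by induction on $t=1,\dots,i'$ that all builders of
team $t$ are in $g$. Once this is known for a team $t'$,
Lemmas~\ref{lem:straight} and~\ref{lem:F}(a) show that $\sigma_{t'}$ has price
at most $F_{b_{t'}}(0)\le2/X_{t'}$ for every player. Suppose that $j$ is the
smallest index of a builder of team $t$ at home, and consider her route along
$\pi_z$ in $g$. For the trunk and the edges $\sigma_{t'}$ with $t'<t$, she pays
at most $5Y_t^{-4}<Y_t^{-3}$. It remains to bound her price on $\sigma_t$ and
$W_t$.

If $t\le i$, then all of $\sigma_t$ is used by the $K$ residents. By
Lemma~\ref{lem:detour}, it is also used by the $n_{i+1}\ge\eta m\ge3B$ detectors
of team $i+1$. So she pays at most $F_j(K+3B)+\theta F_j(0)$. If $t>i$, then by
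\eqref{eq:beyond} at least $\eta m$ detectors use her entire part of $W_t$. So
she pays at most $F_j(0)+\theta F_j(\eta m)$. By Lemma~\ref{lem:F}(b) and~(c),
her total price is below $f_j$ in both cases, a contradiction.

\emph{Residents.} A resident in $g$ can now walk from $z$ along $\pi_z$ to
$v_{i'}$. If $i'=3$, she can continue to the end of the excursion by
Lemma~\ref{lem:outside}. The price of this walk is at most
$6/X_3+2^{d+1}/M^2\le7/K^4$. On the excursion itself, which no builder uses,
she pays at least $0.4/(K+B+m)\ge0.2/K$. This contradicts the equilibrium
condition. \qed
\end{proof}

Lemmas~\ref{lem:good} and~\ref{lem:nobad} prove $(*)$ for $z$ and complete the
induction.

\begin{theorem}\label{thm:lower}
$\PoS(k)=\Omega(\log\log k)$.
\end{theorem}
\begin{proof}
By $(*)$, every equilibrium costs at least $0.95\,Zd\,2^{d-2}$. The rings and
the home edges serve all players, at a cost of at most
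$Z2^d+A(2R+\beta)\le2Z2^d$. So the price of stability is at least $d/10$.

The numbers $A$, $\beta$, $\rho$, $R$ and $Z$, and hence the number of players,
can be bounded by a polynomial in $2^d$ and the parameter $M$ of the root. The
game therefore has $2^{2^{O(d)}}$ players. Any larger number of players is
reached by adding players on isolated edges of negligible cost. \qed
\end{proof}

Together with Theorem~\ref{thm:upper}, this gives the following.

\begin{corollary}
For undirected Shapley network design games, each of $\PoS(k)$, $\POPoS(k)$ and
$\POPoA(k)$ is $\Theta(\log\log k)$.
\end{corollary}

\section{Multicast Games}\label{sec:multicast}

A single base network with its residents, and without agents, is a multicast
game. Its potential minimum is already expensive.

\begin{theorem}
For multicast games with $k$ players, the potential-optimal price of stability
and the potential-optimal price of anarchy are $\Theta(\log\log k)$.
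\end{theorem}
\begin{proof}
By~\cite[Theorem~1]{Mam}, every potential minimum of a multicast game costs at
most $2\ln H_k+13$ times the optimum.

For the lower bound, consider a potential minimum of the base network. We show,
in the same order as before, that all residents use their intended paths. A
potential minimum is an equilibrium, so Lemma~\ref{lem:outside} still applies.
Suppose that the stream of $z$ is bad, with indices $i<i'$, and let
$L=\lambda_{i'}-\lambda_i\le1$. By Lemma~\ref{lem:excursion}, the excursion has
length at least $L+\eps$.

Move all $K$ residents of $z$ from the excursion to the part of $\pi_z$ between
$v_i$ and $v_{i'}$. If $i'=3$, they continue as in Lemma~\ref{lem:outside}.
Reduce the resulting walk to a simple path. On the excursion, the potential
drops by at least $(L+\eps)(H_K-H_B)\ge(L+\eps)(1-\eta)H_K$. Elsewhere it rises
by at most $LH_K+K2^{d+1}/M^2\le LH_K+1$. Since $(\eps-2\eta)H_K>1$, the
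potential decreases, a contradiction.

So the potential minimum costs at least $0.95\,d\,2^{d-2}$, while the ring
costs $2^d$. The game has $2^{2^{O(d)}}$ players, and further players can be
attached to $r$ by edges of negligible cost. \qed
\end{proof}

\section{Conclusions}

We showed that the price of stability of undirected Shapley network design
games is $\Theta(\log\log k)$. In the worst case, the best equilibrium is
therefore no better than a potential minimum, up to a constant factor. The
leading constant remains unknown, and our construction needs too many players
to improve the known bounds for small $k$.

The agents in our lower bound have different pairs of terminals, so the
argument does not apply to the price of stability of multicast games. Whether
that is constant remains open. By Section~\ref{sec:multicast}, any bound of
$o(\log\log k)$ for these games has to use equilibria other than potential
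minima.

\end{document}
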